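\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\VF}{\mathcal{VF}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assum}[thm]{Assumptions}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{outline}{Outline}

\begin{document}

\title[Ricci flow and intrinsic flat convergence]{Stability of the Ricci flow under volume-preserving intrinsic flat convergence}
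\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ricci flow of a closed manifold depends continuously on the initial metric in the uniform topology. Motivated by the Gromov--Sormani program for scalar curvature and by the time zero regularity problem, we study initial manifolds that converge only in the volume-preserving intrinsic flat ($\VF$) sense. We assume a lower bound on scalar curvature, and the limit is a closed manifold with a continuous metric. In dimension three we prove that the Ricci flows through singularities converge smoothly to the flow of the limit, apart from components of vanishing total volume. In every dimension the same holds for smooth flows with a common interval of existence. It follows that a Ricci flow on a closed oriented manifold whose distances converge to those of a smooth metric is smooth down to time zero exactly when its scalar curvature is bounded below and its volume converges to that of the metric. The proofs build on the transplantation of Lipschitz functions used by Jauregui, Perales, and Portegies to study capacity. We also give examples and a topological stability theorem in dimension three.
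\end{abstract}

\maketitle

\section{Introduction}
A Ricci flow on a closed manifold $M$ is a family of Riemannian metrics satisfying
$$\partial_t g(t) = -2\Ric_{g(t)}.$$
Each smooth metric $g$ is the initial value of a unique maximal solution \cite{Ham}. By work of Simon \cite{Sim}, Koch--Lamm \cite{KoL}, and Burkhardt-Guim \cite{BG}, a merely continuous metric $g$ also has a canonical flow $g(t)$, $0<t<T_g$, and this flow is stable under $C^0$ perturbations of $g$. Such stability underlies Bamler's proof \cite{Bam1} of Gromov's theorem \cite{Gro} that lower bounds on the scalar curvature $R$ survive $C^0$ limits.

A lower bound on $R$ is far from forcing $C^0$ convergence, since it permits thin wells, tunnels, and changes of topology. Gromov and Sormani have proposed using the Sormani--Wenger intrinsic flat distance instead, and in particular volume-preserving intrinsic flat (``$\VF$'') convergence \cite{SW,Gro,Sor}. Ricci flow is among the suggested ways of understanding the scalar curvature of the limits (see \cite[Section 7]{STY}, for example). This raises a basic problem: \emph{is the Ricci flow continuous under $\VF$-convergence?} Earlier results on flows of weakly converging manifolds assume a much stronger curvature bound \cite{Ric}, or almost Euclidean isoperimetric constants or entropy \cite{Per1,LNN,Neu}. Convergence in the $\VF$ sense provides none of these, and the smooth flows may become singular at times tending to zero (see Section \ref{sec_examples}).

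A closely related problem is that of \emph{time zero regularity}, studied by Deruelle--Schulze--Simon \cite{DSS} and Lee--Topping \cite{LT}: if a Ricci flow defined for $t>0$ attains a smooth metric as $t\to 0$ in a weak sense, such as convergence of distances, when is it smooth down to $t=0$? An example of Topping--Yin shows that some hypothesis is needed \cite{TY,LT}. Regularity is known if $\Ric$ is bounded below and $|\Rm|\leq C/t$ \cite{DSS}, and under a lower bound on the $\mathrm{IC}_1$ curvature, which implies a lower Ricci bound \cite{LT}.

We answer the first question in dimension three, and the second for closed oriented manifolds of any dimension, assuming of the curvature only that $R$ is bounded below. The first theorem uses the singular Ricci flows of Kleiner--Lott \cite{KL1}, which are recalled in Section \ref{sec_background}.

\begin{thm}
\label{thm_three}
Let $(M_i,g_i)$ be closed, connected, oriented Riemannian $3$-manifolds with $R_{g_i}\geq -\Lambda$. Suppose they $\VF$-converge to a closed, connected, oriented $3$-manifold $M$ with a continuous metric $g$. Let $\cM^i$ be the singular Ricci flow starting at $(M_i,g_i)$, and let $0<s<T<T_g$.

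Then for $i$ large, one component of $\cM^i$ over the time interval $[s,T]$ is a smooth Ricci flow on a manifold diffeomorphic to $M$. After pulling back by diffeomorphisms, these flows converge smoothly to $g(t)$ on $M\times[s,T]$. The total volume of the other components tends to zero, uniformly for $t\in[s,T]$.
\end{thm}

\begin{thm}
\label{thm_zero_intro}
Let $h(t)$, $0<t<T$, be a Ricci flow on a closed, connected, oriented manifold $M$, and suppose $d_{h(t)}\to d_g$ uniformly as $t\to0$ for a smooth metric $g$. Then $h(t)$ extends smoothly to $t=0$, with $h(0)=g$, if and only if
$$\inf_{M\times(0,T)}R>-\infty\qquad\text{and}\qquad \lim_{t\to0}\vol(M,h(t))=\vol(M,g).$$
\end{thm}

Theorem \ref{thm_three} should be compared with the stability theorem of Bamler--Kleiner \cite{BK}, which concerns initial metrics that are close in the bi-Lipschitz sense. Its analog for smooth flows in all dimensions is Theorem \ref{thm_smooth}. A lower Ricci bound implies both conditions in Theorem \ref{thm_zero_intro}, by Colding's volume convergence theorem \cite{Col}. We stress that the results of \cite{DSS,LT} are local, whereas ours require closed manifolds.

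Our starting point is the method by which Jauregui, Perales, and Portegies \cite{JPP}, following Portegies \cite{Por}, proved upper semicontinuity of capacity. They place the sequence and its limit in one metric space and extend a test function from the limit, with nearly optimal Lipschitz constants on small disjoint pieces. Convergence of the volume measures then controls its energy. We use this transplantation twice. Applied to coordinate functions, it transfers the almost Euclidean logarithmic Sobolev inequality of $M$ to those densities on $M_i$ that do not concentrate on sets of small volume. Applied to initial data for the heat equation, it identifies the limiting flow.

The restriction to densities that do not concentrate is unavoidable, and it blocks Perelman's pseudolocality argument \cite{Per1}. Our substitute is a gap phenomenon: at a small positive time, the Nash entropy of a point is either very negative or bounded below by a dimensional constant. In the second case the flow is almost Euclidean at that point. Since the entropy is continuous, each component of spacetime is entirely of one type. Wenger's compactness theorem shows that a component of the second type exists. The heat kernel tools in this argument are due to Perelman, Hein--Naber \cite{HN}, Bamler \cite{Bam2}, and, for singular flows, Lai \cite{Lai}.

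\begin{outline}
In Section \ref{sec_background} we collect what is needed about intrinsic flat convergence, Ricci flows, and entropy. Section \ref{sec_main} contains a compactness result for functions on $\VF$-converging manifolds, followed by the main theorems and their proofs. The examples in Section \ref{sec_examples} explain the hypotheses, and Section \ref{sec_applications} draws consequences for scalar curvature and topology in dimension three. Two appendices supply the proofs omitted from Section \ref{sec_background}.
\end{outline}

\section{Background and basic objects}
\label{sec_background}

Throughout, $M$ and $M_i$ are closed, connected, oriented manifolds of dimension $n\geq2$. The metrics $g_i$ on $M_i$ are smooth, the metric $g$ on $M$ is continuous, and $V_i$ and $V$ are their volume measures. We may and do assume $\Lambda\geq 1$.

\subsection{Intrinsic flat convergence}
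The manifold $M$ carries an integral current in the sense of Ambrosio--Kirchheim \cite{AK}, acting on Lipschitz functions by
$$[[M]](f_0,\dots,f_n)=\int_M f_0\,df_1\wedge\dots\wedge df_n.$$
Its boundary is zero and its mass measure is $V$. By \cite[Theorem 4.2]{SW}, $(M_i,g_i)$ converges to $(M,g)$ in the intrinsic flat sense precisely when all these spaces admit distance-preserving maps into a complete, separable metric space $Z$ in which $[[M_i]]\to[[M]]$ in the flat norm. The convergence is \emph{volume-preserving} if the total volumes also converge. We regard $M_i$ and $M$ as subsets of $Z$, and use only that
\begin{equation}
\label{eqn_conv}
[[M_i]]\to[[M]]\ \text{ weakly in } Z,\qquad \vol(M_i,g_i)\to\vol(M,g).
\end{equation}
Mass is lower semicontinuous on open sets, so \eqref{eqn_conv} and the portmanteau theorem give
\begin{equation}
\label{eqn_measures}
V_i\wto V
\end{equation}
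(see \cite[Lemma 2.7]{Por}). Here $\wto$ denotes convergence against bounded continuous functions on $Z$.

\begin{thm}[Wenger \cite{Wen}]
\label{thm_wenger}
Consider integral $n$-currents in complete metric spaces whose masses, boundary masses, and diameters of support are uniformly bounded. After passing to a subsequence, the spaces admit distance-preserving maps into one complete metric space in which the currents converge in the flat norm to an integral current.
\end{thm}

\subsection{Ricci flows}
We use the flow of a continuous metric through the following property.

\begin{thm}[{\cite{Sim,KoL}, \cite[Theorem 1.1 and Section 3]{BG}}]
\label{thm_C0}
There exist a maximal Ricci flow $g(t)$, $0<t<T_g$, on $M$ and $T'\in(0,T_g)$ with the following property. If smooth metrics converge uniformly to $g$, then their Ricci flows eventually exist on $[0,T']$, and for each $t\in(0,T']$ their time-$t$ metrics converge smoothly to $g(t)$ up to diffeomorphisms. If $g$ is smooth, then $g(t)$ is its usual Ricci flow.
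\end{thm}

\begin{lemma}
\label{lemma_isometric}
If two Ricci flows on closed manifolds are isometric at each small positive time, then a single diffeomorphism is an isometry at all times for which both are defined.
\end{lemma}

\begin{proof}
By uniqueness of the flow, an isometry $\varphi_s$ at time $s$ is an isometry at all later times. The isometries at one fixed time form a compact set in $C^\infty$. Take a subsequential limit of $\varphi_s$ as $s\to0$.
\end{proof}

A \emph{Ricci flow spacetime} is a manifold $\cM$ with a time function, a time vector field $\partial_t$, and metrics on the time slices $\cM_t$ that evolve by Ricci flow along $\partial_t$. We write $\cM_{[s,T]}$ for the part with time in $[s,T]$. Kleiner and Lott showed that, as the surgery parameter tends to zero, Perelman's flows with surgery \cite{Per2} from a closed oriented $3$-manifold subconverge smoothly on compact sets to such a spacetime. It is called a \emph{singular Ricci flow}, and it is unique by \cite{BK}. Its slices may be disconnected, noncompact, or empty. For each $T<\infty$ it has the following properties (see \cite[Sections 1 and 5]{KL1} and, for (S3), \cite{KL2}).
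\begin{enumerate}
\item[(S1)] $\cM$ is oriented, and $R$ is proper and bounded below on $\cM_{[0,T]}$. If $z_k\in\cM_{[0,T]}$ and $R(z_k)\to\infty$, then the flows rescaled by $R(z_k)$ and based at $z_k$ subconverge smoothly to a $\kappa$-solution. (This is a complete, nonflat, noncollapsed ancient flow of bounded nonnegative curvature.)
\item[(S2)] The volumes of the slices of $\cM_{[0,T]}$ are bounded, and $R$ is integrable on $\cM_{[0,T]}$.
\item[(S3)] $\cM_t$ is compact for almost every $t$.
\end{enumerate}

\begin{definition}
A \emph{flow} $\cM$ is either the spacetime of a maximal smooth Ricci flow or, when $n=3$, a singular Ricci flow. In both cases $\cM_0$ is a smooth, closed, connected, oriented Riemannian manifold.
\end{definition}

Constant lower bounds on $R$ persist along a flow, by the maximum principle and (S1).

\subsection{Heat kernel and entropy}
Let $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$. For $z\in\cM_t$, $t>0$, let $K=K(z;\cdot)$ be the minimal fundamental solution of $\Box^*K=0$ based at $z$. On $\cM_{t-\tau}$ write $K=(4\pi\tau)^{-n/2}e^{-f}$, and put
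$$v=\big(\tau(2\Delta f-|\nabla f|^2+R)+f-n\big)K,\qquad \cW_z(\tau)=\int_{\cM_{t-\tau}}v,$$
with $v=0$ where $K=0$. The restriction $K_z$ of $K$ to $\cM_0$ is a smooth positive probability density. Integrating over $\cM_0$, we define the heat operator, the Fisher information, and the Nash entropy:
\begin{gather*}
P\phi(z)=\int\phi K_z,\qquad I(z)=\int\frac{|\nabla K_z|^2}{K_z},\\
\cN(z)=-\int K_z\log K_z-\frac n2\log(4\pi t)-\frac n2.
\end{gather*}
Perelman's entropy at time zero is then
\begin{equation}
\label{eqn_W}
\cW(z):=\cW_z(t)=tI(z)+t\int RK_z+\cN(z)-\frac n2.
\end{equation}

For smooth flows the next two propositions are known \cite{Per1,HN,Bam2}. In Appendix A we verify them for singular flows as well.

\begin{prop}
\label{prop_heat}
Let $\cM$ be a flow with $R\geq-\Lambda$, and let $\phi$ be a smooth function on $\cM_0$. Then $P\phi$ solves the heat equation with initial value $\phi$, and the following hold.
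\begin{enumerate}[(a)]
\item On $\cM_t$, $|\nabla P\phi|\leq\Lip(\phi)$ and $|\nabla P\phi|\leq(2t)^{-1/2}\sup|\phi|$.
\item On $\cM_t$, $P(\phi^2)-(P\phi)^2\leq 2tP(|\nabla\phi|^2)\leq 2t\Lip(\phi)^2$.
\item If $u\geq0$ is smooth and bounded on $\cM_{[s,t]}$ and $\Box u\leq0$, then
$$\int_{\cM_t}u+\int_{\cM_{[s,t]}}|\Box u|\leq e^{\Lambda(t-s)}\int_{\cM_s}u.$$
\item If $u_0,\dots,u_n$ are smooth and bounded on $\cM_{[0,t]}$, with $|\nabla u_j|\leq2$ and $\partial_tu_j\in L^2$, then the integrals of $u_0\,du_1\wedge\dots\wedge du_n$ over $\cM_t$ and $\cM_0$ differ by at most $2^n\sum_j\int_{\cM_{[0,t]}}|\partial_tu_j|$.
\item For $z\in\cM_t$ and $0<\tau\leq t$ we have $\cW(z)\leq\cW_z(\tau)\leq0$. Moreover,
\begin{equation}
\label{eqn_soliton}
\int_0^t\int_{\cM_{t-\tau}}2\tau\Big|\Ric+\nabla^2f-\frac{g_{t-\tau}}{2\tau}\Big|^2K\,d\tau\leq-\cW(z),
\end{equation}
where $g_{t-\tau}$ is the metric of the slice.
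\item $\cN$ is continuous on $\cM\setminus\cM_0$.
\end{enumerate}
\end{prop}

By approximation, the bounds on $P\phi$ in terms of $\Lip(\phi)$ extend to Lipschitz $\phi$. Those in terms of $\sup|\phi|$ and $\int\phi$ extend to bounded Borel $\phi$.

\begin{prop}
\label{prop_regular}
There exist $\delta_0\in(0,1)$, $c_0>0$, and a function $\epsilon(\delta)\leq 1$ with $\epsilon(\delta)\to0$ as $\delta\to0$, all depending only on $n$, such that the following holds. Let $\cC$ be a component of $\cM_{[s,T]}$, $0<s<T$, on which $\cW\geq-\delta_0$. Then $\cC$ is a smooth Ricci flow on a closed connected manifold, defined on all of $[s,T]$. If $z\in\cC$ has time $t\geq2s$ and $\cW(z)\geq-\delta\geq-\delta_0$, then
$$t|\Rm|(z)\leq\epsilon(\delta),\qquad \vol B(z,\sqrt t)\geq c_0t^{n/2}.$$
\end{prop}

Finally, we need a logarithmic Sobolev inequality on the limit. It is proved in Appendix B.

\begin{lemma}
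\label{lemma_LS}
For every $\delta>0$ there exists $\tau_\delta>0$ such that, if $0<\tau\leq\tau_\delta$ and $w\in W^{1,2}(M)$ satisfies $\int w^2dV=1$, then
$$\int_M w^2\log w^2\,dV+\frac n2\log(4\pi\tau)+n\leq4\tau\int_M|\nabla w|^2dV+\delta.$$
\end{lemma}

\section{Stability of the Ricci flow}
\label{sec_main}

The main theorems will all be deduced from one technical statement, Theorem \ref{thm_technical}. We begin with the part of the argument that involves no curvature.

\subsection{Transplanted charts}
Assume \eqref{eqn_conv}, and fix $a\in(0,\frac1{2n})$ and $p\in M$. Let $B\subset Z$ be the open ball of radius $r$ about $p$. Since $g$ is continuous, for small $r$ there is a positively oriented chart $x$ on $B\cap M$ such that
$$(1-a)\,d_g(q,q')\leq|x(q)-x(q')|\leq d_g(q,q').$$
We call $B$ an \emph{$a$-ball} if, in addition, the sphere of radius $r$ about $p$ is $V$-null. This excludes only countably many radii.

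Extend each component of $x$ to a bounded $1$-Lipschitz function on $Z$, obtaining a map $X:Z\to\R^n$. Let $J_i$ and $J$ be the Jacobian determinants of $X|_{M_i}$ and $X|_M$. Hadamard's inequality gives $|J_i|\leq1$. From \eqref{eqn_conv} and \eqref{eqn_measures},
\begin{equation}
\label{eqn_jacobian}
(1-J_i)V_i\wto(1-J)V,\qquad\text{and}\qquad 0\leq1-J\leq na\ \text{ on }B\cap M.
\end{equation}
Thus the differential of the transplanted chart is almost orthogonal on most of $B\cap M_i$. We first apply this to sets (compare the convergence of regions in \cite{JL}).

\begin{lemma}
\label{lemma_sets}
Let $E_i\subset M_i$ have uniformly bounded perimeters, and suppose $\chi_{E_i}V_i\wto\theta V$. Then $\theta\in\{0,1\}$ almost everywhere.
\end{lemma}

\begin{proof}
Clearly $0\leq\theta\leq1$. Fix $a$ and $p$. By the coarea formula and Fatou's lemma, for almost every small $r$ the ball $B$ is an $a$-ball and the perimeters of $E_i\cap B$ are bounded along a subsequence. The current $X_\#[[E_i\cap B]]$ is integration against an integer-valued function $b_i$ on $\R^n$. These functions are bounded in $BV$ and supported in a fixed compact set. So a further subsequence converges in $L^1$ to an integer-valued function $b$.

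For continuous $\phi:\R^n\to[-1,1]$ we have
$$\int_{\R^n}\phi\, b_i=\int_{E_i\cap B}\phi(X)J_i\,dV_i.$$
By \eqref{eqn_jacobian}, replacing $J_i$ with $1$ changes the right side by at most $naV(B)+o(1)$. The resulting integral tends to $\int_B\phi(x)\theta\,dV$, which is within $naV(B)$ of $\int_B\phi(x)\theta J\,dV$. Since $\phi$ is arbitrary, the $L^1$ distance between $b$ and $\theta\circ x^{-1}$ on $x(B\cap M)$ is at most $2naV(B)$. Therefore
$$(1-na)\int_B\min\{\theta,1-\theta\}\,dV\leq2naV(B).$$
Take $p$ to be a Lebesgue point of $\theta$, let $r\to0$, and then let $a\to0$.
\end{proof}

\begin{prop}
\label{prop_compact}
Let $w_i\geq0$ be smooth functions on $M_i$ with $\int(w_i^2+|\nabla w_i|^2)\,dV_i$ bounded. After passing to a subsequence, there exists $w\in W^{1,2}(M)$ such that
\begin{equation}
\label{eqn_strong}
\int\phi(q,w_i(q))\,dV_i(q)\to\int\phi(q,w(q))\,dV(q)
\end{equation}
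for every bounded continuous $\phi:Z\times\R\to\R$, and
\begin{equation}
\label{eqn_lsc}
\int|\nabla w|^2dV\leq\liminf_{i\to\infty}\int|\nabla w_i|^2dV_i.
\end{equation}
\end{prop}

\begin{proof}
The measures $(\mathrm{id},w_i)_\#V_i$ on $Z\times\R$ are tight, by \eqref{eqn_measures} and the $L^2$ bound. A subsequence converges to a measure with first marginal $V$, which we disintegrate into probability measures $\gamma_q$ on $\R$, $q\in M$. For all but countably many $\ell$,
$$\chi_{\{w_i>\ell\}}V_i\wto\theta_\ell V,\qquad\theta_\ell(q)=\gamma_q((\ell,\infty)).$$
For almost every $\ell$, the coarea formula and Fatou's lemma bound the perimeters of $\{w_i>\ell\}$ along some subsequence, so $\theta_\ell\in\{0,1\}$ almost everywhere by Lemma \ref{lemma_sets}. Using a countable dense set of such $\ell$, we see that almost every $\gamma_q$ is a point mass, say at $w(q)$. This proves \eqref{eqn_strong}, and $w\in L^2$.

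In proving \eqref{eqn_lsc} we may truncate, and so assume that the $w_i$ are uniformly bounded Lipschitz functions. Let $B$ be an $a$-ball. Let $Y$ be a smooth vector field with compact support in $x(B\cap M)$, and let $\beta$ be its contraction with the Euclidean volume form. Choose a Lipschitz function $\zeta:Z\to[0,1]$, supported in $B$, that equals $1$ near $x^{-1}(\spt Y)$. Stokes' theorem on $M_i$ gives
\begin{equation}
\label{eqn_stokes}
\int\zeta w_i(\dv Y)(X)J_i\,dV_i=-\int_{M_i}\zeta\,dw_i\wedge X^*\beta-\int_{M_i}w_i\,d\zeta\wedge X^*\beta.
\end{equation}
The last integrand is uniformly bounded and vanishes outside a fixed closed set disjoint from $M$. So the last integral tends to zero by \eqref{eqn_measures}.

The left side of \eqref{eqn_stokes} tends to $\int_{\R^n}(w\circ x^{-1})\dv Y$. Indeed, if $w_i$ and $w$ are replaced with a single bounded Lipschitz function $\tilde w$ on $Z$, this is \eqref{eqn_conv}. The error in the replacement is controlled by $\int|w_i-\tilde w|\,dV_i$, which tends to $\int|w-\tilde w|\,dV$ by \eqref{eqn_strong} and can be made arbitrarily small.

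The matrices whose rows have length at most $1$ form a compact set, and those among them of determinant $1$ are orthogonal. Hence for each $\eta>0$ there is a constant $C_\eta$, independent of $a$, with
$$|X^*\beta|^2\leq\big(1+\eta+C_\eta(1-J_i)\big)|Y(X)|^2\qquad\text{on }M_i.$$
Now \eqref{eqn_jacobian}, \eqref{eqn_stokes}, and the Cauchy--Schwarz inequality yield
$$\Big(\int_{\R^n}(w\circ x^{-1})\dv Y\Big)^2\leq\frac{1+\eta+C_\eta na}{1-na}\int_{\R^n}|Y|^2\cdot\liminf_{i\to\infty}\int_B|\nabla w_i|^2dV_i.$$
It follows that $w\in W^{1,2}(M)$ and
$$\int_B|\nabla w|^2dV\leq\frac{1+\eta+C_\eta na}{(1-na)^2}\liminf_{i\to\infty}\int_B|\nabla w_i|^2dV_i.$$
By Vitali's theorem, almost all of $M$ is covered by countably many $a$-balls that are disjoint in $M$. They are also disjoint in $Z$, because $M$ is a length space. Sum over these balls, let $a\to0$, and then let $\eta\to0$.
\end{proof}

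\subsection{Main results and proofs}
Along with Theorem \ref{thm_three}, our main results are the following. The second is a more general form of Theorem \ref{thm_zero_intro}.

\begin{thm}
\label{thm_smooth}
Suppose $(M_i,g_i)$ $\VF$-converges to $(M,g)$ and $R_{g_i}\geq-\Lambda$. Let $g_i(t)$, $0\leq t<T_i$, be the maximal smooth Ricci flows, and assume $\inf_iT_i>0$. Then $\liminf_i T_i\geq T_g$, and for $i$ large there are diffeomorphisms $\varphi_i:M\to M_i$ such that $\varphi_i^*g_i(t)\to g(t)$ smoothly on compact subsets of $M\times(0,T_g)$.
\end{thm}

\begin{remark}
For K\"ahler manifolds with nef canonical bundle one has $T_i=\infty$ \cite{TZ}, so the assumption on $T_i$ is automatic in that class.
\end{remark}

\begin{thm}
\label{thm_zero}
Let $h(t)$, $0<t<T$, be a Ricci flow on a closed, connected, oriented manifold $N$, with $R\geq-\Lambda$. Suppose that for some sequence $t_i\to0$ one of the following holds:
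\begin{enumerate}[(i)]
\item $(N,h(t_i))$ $\VF$-converges to $(M,g)$;
\item $N=M$, $d_{h(t_i)}\to d_g$ uniformly, and $\vol(M,h(t_i))\to\vol(M,g)$.
\end{enumerate}
Then $h(t)=\varphi^*g(t)$ for some diffeomorphism $\varphi:N\to M$. In particular, if $g$ is smooth, then $h(t)$ extends smoothly to $t=0$.
\end{thm}

To treat smooth and singular flows together, we work in the following setting.

\begin{assum}
\label{assum}
The manifolds $(M_i,g_i)$ and $(M,g)$ lie in $Z$ and satisfy \eqref{eqn_conv}, and $R_{g_i}\geq-\Lambda$. For each $i$, $\cM^i$ is a flow starting at $(M_i,g_i)$, and all these flows are defined on a common interval $[0,T_*]$, $T_*>0$. (For singular flows the last condition is vacuous, as empty slices are allowed.)
\end{assum}

\begin{thm}
\label{thm_technical}
Suppose Assumptions \ref{assum} hold, and let $0<s<T<T_g$. For $i$ large, some component of $\cM^i_{[s,T]}$ can be identified with $M\times[s,T]$ in such a way that its metrics converge smoothly to $g(t)$. The volume of the rest of $\cM^i_t$ tends to zero, uniformly for $t\in[s,T]$.
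\end{thm}

The proof requires four lemmas. The first is the entropy gap. From \eqref{eqn_W} and $\cW\leq0$, and from Proposition \ref{prop_heat}(b) with $\phi=\log K_z$, every $z\in\cM^i_t$ satisfies
\begin{equation}
\label{eqn_fisher}
tI(z)\leq\frac n2+\Lambda t-\cN(z),\qquad\sigma(z)^2\leq2tI(z).
\end{equation}
Here $\sigma(z)^2$ is the variance of $\log K_z$ with respect to $K_zV_i$. This way of bounding the variance comes from \cite[Section 5]{Bam2}. For $\delta\in(0,1]$, set $t_\delta=\min\{\tau_\delta,\delta/\Lambda,T_*\}$.

\begin{lemma}
\label{lemma_gap}
Suppose Assumptions \ref{assum} hold. Let $\delta\in(0,1]$, $0<s<t_\delta$, and $A>0$. For $i$ large, every $z\in\cM^i_{[s,t_\delta]}$ with $\cN(z)\geq-A$ satisfies
$$\cW(z)>-3\delta\qquad\text{and}\qquad\cN(z)>-n-4.$$
\end{lemma}

\begin{proof}
Suppose that points $z_i$ violate the claim along a subsequence. By \eqref{eqn_fisher}, the numbers $\cN(z_i)$, $I(z_i)$, and $\sigma(z_i)$ are bounded. So we may assume $\cN(z_i)\to\cN_\infty$, $I(z_i)\to I_\infty$, and that the times of the $z_i$ converge to some $t\in[s,t_\delta]$.

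The mean and variance of $\log K_{z_i}$ are bounded, so $\int K_{z_i}(\log K_{z_i})^2dV_i\leq C$. Hence for $L\geq e$,
\begin{equation}
\label{eqn_tail}
\int_{\{K_{z_i}>L\}}K_{z_i}(1+\log K_{z_i})\,dV_i\leq\frac{2C}{\log L}.
\end{equation}
Apply Proposition \ref{prop_compact} to $w_i=K_{z_i}^{1/2}$. By \eqref{eqn_strong}, \eqref{eqn_lsc}, and \eqref{eqn_tail}, the limit $w$ satisfies $\int w^2dV=1$ and
$$\int w^2\log w^2\,dV=\lim_{i\to\infty}\int K_{z_i}\log K_{z_i}\,dV_i,\qquad 4\int|\nabla w|^2dV\leq I_\infty.$$
Lemma \ref{lemma_LS} therefore gives, for $0<\tau\leq t$,
\begin{equation}
\label{eqn_limit_LS}
\tau I_\infty+\cN_\infty-\frac n2+\frac n2\log\frac t\tau\geq-\delta.
\end{equation}
Taking $\tau=t$ and using \eqref{eqn_W}, we get $\liminf\cW(z_i)\geq-\delta-\Lambda t\geq-2\delta$. Taking $\tau=t/2$ and using the first inequality of \eqref{eqn_fisher}, we get
$$\cN_\infty\geq-2\delta-\Lambda t-n\big(\log2-\tfrac12\big)\geq-n-3.$$
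Thus $z_i$ satisfies both inequalities for $i$ large, a contradiction.
\end{proof}

Next we show that there are points to which Lemma \ref{lemma_gap} applies.

\begin{lemma}
\label{lemma_survive}
Suppose Assumptions \ref{assum} hold. For almost every sufficiently small $t>0$, there are a subsequence and points $z_i\in\cM^i_t$ with $\inf_i\cN(z_i)>-\infty$.
\end{lemma}

\begin{proof}
Choose bounded $1$-Lipschitz functions $f_0,\dots,f_n$ on $Z$ for which $c=[[M]](f_0,\dots,f_n)$ is positive. By \eqref{eqn_conv} and smoothing, for $i$ large there are uniformly bounded, smooth, $2$-Lipschitz functions $f^i_j$ on $M_i$ with $[[M_i]](f^i_0,\dots,f^i_n)\geq c/2$. Let $u_j=Pf^i_j$, so that $|\nabla u_j|\leq2$.

Since $\Box|\nabla u_j|^2=-2|\nabla^2u_j|^2$, Proposition \ref{prop_heat}(c) bounds the integral of $|\nabla^2u_j|^2$ over $\cM^i_{[0,t]}$, uniformly in $i$ and in $t\leq\min\{1,T_*\}$. It also bounds the volumes of the slices. Hence $\int_{\cM^i_{[0,t]}}|\partial_tu_j|\leq C\sqrt t$. By Proposition \ref{prop_heat}(d), for all $t$ below a threshold independent of $i$,
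\begin{equation}
\label{eqn_nonzero}
\int_{\cM^i_t}u_0\,du_1\wedge\dots\wedge du_n\geq\frac c4.
\end{equation}

Fix such a $t$ for which every $\cM^i_t$ is compact; by (S3) this excludes a null set. Equip $\cM^i_t$ with its Riemannian distance truncated at $1$. By Theorem \ref{thm_wenger}, a subsequence of the currents $[[\cM^i_t]]$ converges in the flat norm in some metric space. The $u_j$ extend to that space with bounds and Lipschitz constants independent of $i$, so \eqref{eqn_nonzero} shows that the limit is nonzero. Apply lower semicontinuity of mass to the open ball of radius $\sqrt t/8$ about a point in the support of the limit. This produces $z_i\in\cM^i_t$ and $c'>0$ with
$$\vol B(z_i,\sqrt t/4)\geq c'\qquad\text{for $i$ large.}$$

Let $m_i=\int K_{z_i}\log K_{z_i}\,dV_i$ and $E_i=\{\log K_{z_i}\geq m_i-2\sigma(z_i)\}\subset M_i$. Chebyshev's inequality gives $P\chi_{E_i}(z_i)\geq3/4$. By Proposition \ref{prop_heat}(a), $P\chi_{E_i}\geq1/2$ on $B(z_i,\sqrt t/4)$. Using Proposition \ref{prop_heat}(c) and $\int K_{z_i}dV_i=1$, we find
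$$\frac{c'}2\leq e^{\Lambda t}V_i(E_i)\leq e^{\Lambda t}e^{-m_i+2\sigma(z_i)}.$$
So $m_i-2\sigma(z_i)$ is bounded above. But $m_i+\cN(z_i)$ is constant, while $\sigma(z_i)^2\leq n+2\Lambda t-2\cN(z_i)$ by \eqref{eqn_fisher}. It follows that $\cN(z_i)$ is bounded below.
\end{proof}

\begin{lemma}
\label{lemma_limit}
Suppose Assumptions \ref{assum} hold. After passing to a subsequence, there exist $T_0>0$, points $z_i\in\cM^i_{T_0}$, and a Ricci flow $h(t)$, $0<t\leq T_0$, on a closed connected manifold $N$, with the following properties.
\begin{enumerate}[(a)]
\item For each $s\in(0,T_0)$ and $i$ large, the component of $\cM^i_{[s,T_0]}$ containing $z_i$ is a smooth flow on $N$. These flows converge smoothly to $h(t)$ on compact subsets of $N\times(0,T_0]$.
\item $t\sup_N|\Rm_{h(t)}|\to0$ as $t\to0$, and every $h(t)$-ball of radius $\sqrt t$ has volume at least $c_0t^{n/2}$.
\end{enumerate}
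\end{lemma}

\begin{proof}
Take $T_0\leq t_{\delta_0/3}$ and $z_i\in\cM^i_{T_0}$ from Lemma \ref{lemma_survive}. Choose $A\geq n+4$ with $\cN(z_i)\geq-A$ for all $i$. Fix $s$, and let $\cC_i$ be the component in (a). By Lemma \ref{lemma_gap}, for $i$ large the function $\cN$ never takes the value $-n-4$ on $\cC_i$, and it exceeds that value at $z_i$. Since $\cN$ is continuous and $\cC_i$ is connected, $\cN>-n-4$ on all of $\cC_i$.

A second application of Lemma \ref{lemma_gap} gives $\cW>-\delta_0$ on $\cC_i$. By Proposition \ref{prop_regular}, $\cC_i$ is a smooth flow on the component of $\cM^i_{T_0}$ containing $z_i$, with curvature bounds and lower volume bounds at times $t\geq2s$. The total volume is bounded by Proposition \ref{prop_heat}(c), so the diameters are bounded too. Letting $s\to0$, Hamilton's compactness theorem \cite{Ham2} gives (a) and the volume bound in (b).

Finally, let $\delta\leq\delta_0/3$ and $t\leq\min\{t_\delta,T_0\}$, and take $s\leq t/2$. For $i$ large, Lemma \ref{lemma_gap} gives $\cW>-3\delta$ on the time-$t$ slice of $\cC_i$. So $t|\Rm_{h(t)}|\leq\epsilon(3\delta)$, which completes the proof of (b).
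\end{proof}

It remains to recognize $h(t)$. For this we transplant functions a second time and let them evolve by the heat equation. (Heat flows of distance coordinates play a similar role in \cite{DSS}.)

\begin{lemma}
\label{lemma_identify}
In the setting of Lemma \ref{lemma_limit}, for small $t$ there are diffeomorphisms $\Phi_t:N\to M$ such that $(\Phi_t)_*h(t)\to g$ uniformly as $t\to0$.
\end{lemma}

\begin{proof}
If $F$ is a bounded continuous function on $Z$, then the solutions $P(F|_{M_i})$ subconverge smoothly to a solution of the heat equation on $(N,h(t))$. If $|F|\leq\eta$ on $M$, then $\int(|F|-\eta)_+dV_i\to0$ by \eqref{eqn_measures}. In that case Proposition \ref{prop_heat}(c) shows that every such limit is bounded by $\eta$. Since $C(M)$ is separable, we can pass to one subsequence along which the limit exists for all $F$ and depends only on $\phi=F|_M$. Call it $H\phi$.

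The operator $H$ is linear and positive, with $H1=1$, so $H\phi(q,t)$ is the integral of $\phi$ against a probability measure on $M$. A Lipschitz function on $M$ extends to $Z$ with the same range and the same Lipschitz constant. Proposition \ref{prop_heat}(a)--(c) and \eqref{eqn_measures} thus give
\begin{gather}
|\nabla H\phi|\leq\Lip(\phi),\qquad H(\phi^2)-(H\phi)^2\leq2t\Lip(\phi)^2,\label{eqn_H1}\\
\int_NH\phi\,dV_{h(t)}\leq e^{\Lambda t}\int_M\phi\,dV\qquad\text{if }\phi\geq0.\label{eqn_H2}
\end{gather}

Fix $a\in(0,\frac12)$ and a smooth metric $g_a$ with $(1-a)g\leq g_a\leq g$. Let $\iota:(M,g_a)\to\R^k$ be a smooth Riemannian isometric embedding, and set $\Psi=H\iota$. Applying \eqref{eqn_H1} to linear functions of $\iota$, we see that $\Psi(\cdot,t)$ is $1$-Lipschitz and that
\begin{equation}
\label{eqn_variance}
H\big(|\iota-\Psi(q,t)|^2\big)(q,t)\leq2kt.
\end{equation}
In particular $\Psi(\cdot,t)$ takes values within $\sqrt{2kt}$ of $\iota(M)$. For small $t$, let $\Phi_t:N\to M$ be its composition with the nearest point projection.

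Take any $q_j\in N$ and $t_j\to0$. By Lemma \ref{lemma_limit}(b), the rescaled flows $t_j^{-1}h(t_js)$, based at $q_j$, subconverge for $s\in(0,\infty)$ to a static flat manifold with Euclidean volume growth, that is, to $(\R^n,0)$. With $y_j=\iota(\Phi_{t_j}(q_j))$, the submanifolds $t_j^{-1/2}(\iota(M)-y_j)$ subconverge smoothly to an $n$-plane $\Pi$. Consider
$$\psi_j(q,s)=t_j^{-1/2}\big(\Psi(q,t_js)-y_j\big).$$
These maps solve the heat equation, are $1$-Lipschitz in space, and satisfy $|\psi_j(q_j,1)|\leq\sqrt{2k}$. By interior estimates they subconverge smoothly to a solution $\psi:\R^n\times(0,\infty)\to\R^k$ with $|\nabla\psi|\leq1$ in operator norm and $|\partial_s\psi|\leq Cs^{-1/2}$. So $\psi$ is the heat extension of a $1$-Lipschitz map $\psi_0$. By \eqref{eqn_variance}, $\psi_0$ takes values in $\Pi$, and hence so does $\psi$. The rescalings of $\Phi_{t_j}$ therefore converge smoothly to $\psi(\cdot,1)$.

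Let $\xi\geq0$ be a compactly supported Lipschitz function on $\R^k$, and let $\phi_j=\xi(t_j^{-1/2}(\iota-y_j))$. By \eqref{eqn_variance},
$$|H\phi_j(q,t_js)-\xi(\psi_j(q,s))|\leq\Lip(\xi)\sqrt{2ks}.$$
Insert $\phi_j$ in \eqref{eqn_H2}, restrict the left side to a ball of rescaled radius $\rho$, and divide by $t_j^{n/2}$. Letting $j\to\infty$, then $s\to0$, and then $\rho\to\infty$, we obtain
\begin{equation}
\label{eqn_push}
\int_{\R^n}\xi\circ\psi_0\leq(1-a)^{-n/2}\int_\Pi\xi.
\end{equation}

A $1$-Lipschitz map $\psi_0:\R^n\to\Pi$ satisfying \eqref{eqn_push} with $a=0$ is an isometry. Indeed, the union of two balls of equal large radius about $p$ and $p'$ is mapped into the union of the balls of that radius about $\psi_0(p)$ and $\psi_0(p')$. By \eqref{eqn_push}, the second union has at least the volume of the first. This volume increases strictly with the distance between the centers, so $|\psi_0(p)-\psi_0(p')|\geq|p-p'|$.

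Identify $\Pi$ with $\R^n$ and normalize $\psi_0$ by a translation. The Arzel\`a--Ascoli theorem now shows that, given $\eta>0$, there is $a\in(0,\eta)$ such that \eqref{eqn_push} forces the differential of $\psi(\cdot,1)$ at the origin to lie within $\eta$ of a linear isometry. Since $(q_j,t_j)$ was arbitrary, for this $a$ and all small $t$ we have
$$|\Phi_t^*g-h(t)|_{h(t)}\leq C(n)\eta.$$
For small $\eta$, then, $\Phi_t$ is a covering map. It has one sheet, because $\vol(N,h(t))\leq e^{\Lambda t}\vol(M,g)$ by \eqref{eqn_H2}. Letting $\eta\to0$ sufficiently slowly as $t\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_technical}]
It suffices to show that every subsequence has a further subsequence for which the conclusion holds. Apply Lemmas \ref{lemma_limit} and \ref{lemma_identify}. The Ricci flow of $(\Phi_r)_*h(r)$ is isometric at time $t$ to $h(r+t)$. Letting $r\to0$ in Theorem \ref{thm_C0} shows that $h(t)$ is isometric to $g(t)$ for each small $t$. By Lemma \ref{lemma_isometric}, we may identify $N$ with $M$ so that $h(t)=g(t)$. In particular $T_0<T_g$.

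Together with Lemma \ref{lemma_limit}(a), this proves convergence up to time $T_0$. By continuous dependence on smooth initial data, the flows on these components continue smoothly until time $T$ and converge to $g(t)$. In the singular case the continuation is still a component of $\cM^i$ over the time interval, since $R$ is proper.

For the last assertion, let $0<s'<s$. Apply Proposition \ref{prop_heat}(c) first to the characteristic function of the other components of $\cM^i_{[s',T]}$, and then to the constant $1$ on $\cM^i_{[0,s']}$. The volume of the other components at any time in $[s,T]$ is at most
$$e^{\Lambda T}\big(e^{\Lambda s'}\vol(M,g)-\vol(N,h(s'))\big)+o(1)$$
as $i\to\infty$. By Lemma \ref{lemma_identify}, the first term tends to zero with $s'$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_three} and \ref{thm_smooth}]
In both cases Assumptions \ref{assum} hold, and Theorem \ref{thm_three} is Theorem \ref{thm_technical} for singular flows. For smooth flows there is only one component. So Theorem \ref{thm_smooth} follows from Theorem \ref{thm_technical} by a diagonal argument as $s\to0$ and $T\to T_g$.
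\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_zero} and \ref{thm_zero_intro}]
Let $(M_i,g_i)=(N,h(t_i))$. In case (i), \eqref{eqn_conv} holds by hypothesis. We claim that it also holds in case (ii). Put $\varepsilon_i=\sup|d_{g_i}-d_g|+1/i$. Let $Z$ be the disjoint union of $M$ and the $M_i$, with
$$d_Z(q,q')=\inf_{p\in M}\big(d_{g_i}(q,p)+\varepsilon_i+d_g(p,q')\big),\qquad q\in M_i,\ q'\in M,$$
and with distances between different $M_i$ measured through $M$. This is a compact metric space.

Extend a smooth embedding $M\to\R^k$ to a Lipschitz map on $Z$, and compose with the nearest point projection. For $i$ large this gives uniformly Lipschitz maps $r_i:M_i\to M$ with $\sup_q d_Z(q,r_i(q))\to0$. They are homotopic to the identity, so $r_{i\#}[[M_i]]=[[M]]$. If $F=(f_0,\dots,f_n):Z\to\R^{n+1}$ is Lipschitz, then the straight-line homotopy from $F|_{M_i}$ to $F\circ r_i$ has $(n+1)$-volume tending to zero. By Stokes' theorem, $[[M_i]](F)\to[[M]](F)$, which proves the claim.

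Theorem \ref{thm_technical}, applied to the flows $h(t_i+t)$, shows that $h(t)$ is isometric to $g(t)$ for each small $t$. Lemma \ref{lemma_isometric} gives $h(t)=\varphi^*g(t)$, proving Theorem \ref{thm_zero}.

In Theorem \ref{thm_zero_intro} the two conditions are clearly necessary. If they hold, then $h(t)$ extends smoothly to $t=0$ by case (ii). The metric $h(0)$ has the same distance function as $g$, so it equals $g$.
\end{pro
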